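\documentclass[12pt]{amsart}
\usepackage[top=1in, bottom=1in, left=1in, right=1in]{geometry}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\SN}{{\mathbb N}}
\newcommand{\SR}{{\mathbb R}}
\newcommand{\CF}{{\mathcal F}}
\newcommand{\CN}{{\mathcal N}}
\newcommand{\CM}{{\mathcal M}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\CU}{{\mathcal U}}
\newcommand{\CW}{{\mathcal W}}
\newcommand{\eq}[2]{\begin{equation}\label{#1}\begin{split} #2 \end{split}\end{equation}}

\numberwithin{equation}{section}

\begin{document}

\title[Small partial sums and analytic continuation]{Multiplicative functions which are small on average come from entire functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a multiplicative function with $|\Lambda_f|\le D\Lambda$ and $\sum_{n\le x}f(n)\ll x/(\log x)^A$, where $A>D+1$. We show that, for any $0<\beta<A-D-1$, the Dirichlet series of $f$ can be made entire by changing each $f(p)$ by at most $(\log p)^{-\beta}$. If the same saving holds in intervals of length $x^{1-\kappa}$, then it can be made an element of the Selberg class. The threshold $D+1$ cannot be lowered.
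\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{intro}

The classical way to prove that a multiplicative function $f$ has small partial sums is to continue its Dirichlet series $L(s,f)=\sum_{n\ge1}f(n)/n^s$ across the line $\Re(s)=1$ and to shift a contour. In this paper we show that, up to a negligible change of $f$, an analytic continuation is the only possible reason for such cancellation.

Given $D\in\SN$, let $\CF(D)$ be the class of multiplicative functions $f$ with $|\Lambda_f|\le D\Lambda$, where $-(L'/L)(s,f)=L(s,\Lambda_f)$. Thus $\CF(1)$ contains all completely multiplicative functions of modulus at most $1$. We consider the functions $f\in\CF(D)$ for which
\eq{small}{
\sum_{n\le x}f(n)\ll\frac{x}{(\log x)^A}\quad(x\ge2).
}
When $A>1$, this is more cancellation than Hal\'asz's theorem can detect. Koukoulopoulos \cite{K13} asked which multiplicative functions satisfy \eqref{small}. For completely multiplicative $f\in\CF(1)$ and $A>2$, he proved that $f(p)$ has mean value zero unless $f$ pretends to be $\mu(n)n^{it}$ for some $t$. This was extended to $\CF(D)$ by Koukoulopoulos and Soundararajan \cite{KS} for $A>D+2$, and by Sachpazis \cite{Sa} for $A>D+1$. They obtained real numbers $\gamma_1,\dots,\gamma_d$, with $d\le D$, such that
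\eq{structure}{
\sum_{p\le x}\big(f(p)+p^{i\gamma_1}+\cdots+p^{i\gamma_d}\big)\log p=o(x)\quad(x\to\infty).
}

Relation \eqref{structure} is necessary for \eqref{small}, but far from sufficient. It is what the explicit formula would give if $L(s,f)$ were holomorphic beyond the line $\Re(s)=1$, and further predictions of this kind are confirmed in \cite{K26}. However, the series $L(s,f)$ need not have any such continuation. For $\beta>0$, let $\CN(\beta)$ be the class of completely multiplicative functions $g$ such that
\[
g(p)=0\quad(p\le7)\qquad\text{and}\qquad|g(p)|\le(\log p)^{-\beta}\quad(p>7).
\]
The Euler product of such a function converges absolutely for $\Re(s)\ge1$. If $\chi$ is a non-principal character, $\beta$ is large and $g(p)=(\log p)^{-\beta}$ for $p>7$, then $\chi*g$ satisfies \eqref{small}, although $L(s,\chi*g)$ is singular at $s=1$. Our first theorem says that a factor of this kind is the only obstruction. Here and below, $s=\sigma+it$ and $\tau=2+|t|$.

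\begin{theorem}\label{entire}
Let $f\in\CF(D)$ satisfy \eqref{small} for some $A>D+1$, and let $\beta,\theta>0$ with $\beta+\theta<A-D-1$. There is a function $g\in\CN(\beta)$ such that $L(s,f*g)$ extends to an entire function. Moreover, in every vertical strip we have that
\eq{growth}{
|L(s,f*g)|\le\exp\big\{O(\tau^{1/\theta})\big\}.
}
\end{theorem}

Note that $|(f*g)(p)-f(p)|\le(\log p)^{-\beta}$ for every prime $p$, not merely on average. If the cancellation persists in short intervals, say
\eq{short}{
\sum_{x<n\le x+y}f(n)\ll\frac{x^{1-\kappa}}{(\log x)^A}\quad(x\ge2,\ 0\le y\le x^{1-\kappa}),
}
then we can produce a functional equation too. Recall that the Selberg class \cite{Sel} consists of the series $F(s)=L(s,a)$, with $a$ multiplicative, $a(n)\ll_\epsilon n^\epsilon$ and $\Lambda_a(n)\ll n^\vartheta$ for some $\vartheta<1/2$, which have the following properties. The function $(s-1)^mF(s)$ is entire of finite order for some integer $m\ge0$, and there is a factor $\gamma(s)=cQ^s\prod_j\Gamma(\lambda_js+\mu_j)$, with $|c|=1$, $Q>0$, $\lambda_j>0$ and $\Re(\mu_j)\ge0$, such that $(\gamma F)(s)=\overline{(\gamma F)(1-\bar s)}$.

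\begin{theorem}\label{selberg}
Let $f\in\CF(D)$ satisfy \eqref{short} for some $A>D+1$ and $\kappa\in(0,1/2]$, and let $0<\beta<A-D-1$. There is a function $g\in\CN(\beta)$ such that $L(s,f*g)$ is an entire element of the Selberg class. Its gamma factor is $Q^s\Gamma(s+3)^k$ for some $Q>0$ and $k\in\SN$.
\end{theorem}

Both theorems have converses. In particular, the question of \cite{K13} has a complete answer when every power of the logarithm is to be saved.

\begin{cor}\label{iff}
Let $f\in\CF(D)$.
\begin{enumerate}
\item[(a)] Relation \eqref{small} holds for every $A$ if and only if, for all $\beta,\theta>0$, there is some $g\in\CN(\beta)$ such that $L(s,f*g)$ is entire and satisfies \eqref{growth} in vertical strips.
\item[(b)] Relation \eqref{short} holds for every $A$, with some $\kappa=\kappa(A)\in(0,1/2]$, if and only if, for all $\beta>0$, there is some $g\in\CN(\beta)$ such that $L(s,f*g)$ is an entire element of the Selberg class.
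\end{enumerate}
\end{cor}

Theorem \ref{entire} also attaches to $f$ a set of zeroes, independent of $x$, which governs its sums over primes.

\begin{cor}\label{explicit}
In the setting of Theorem \ref{entire}, let $\rho$ run over the zeroes of $L(s,f*g)$ with $\Re(\rho)\ge1/2$, counted with multiplicity. Then
\[
\sum_{p\le x}f(p)\log p=-\sum_\rho\frac{x^\rho}{\rho}e^{(\rho/T)^2}+O\Big(\frac xT\Big)\quad\big(x\ge3,\ 2\le T\le(\log x)^\beta\big).
\]
\end{cor}

The zeroes on the line $\sigma=1$ account for the terms $p^{i\gamma_j}$ in \eqref{structure}. We stress that our implied constants depend on $f$. We do not seek the uniformity in the conductor achieved in \cite{K13,K26}.

\begin{remark}
Theorems \ref{entire} and \ref{selberg} fail for every $\beta>0$ if $A<D+1$. Indeed, take $z\in(D-1,D)$ with $z\ge A-1$, and let $L(s,f)=\zeta(s)^{-z}$. Ramachandra's version of the Selberg--Delange method in intervals of length $x^{7/12+\epsilon}$ \cite{Ra} shows that $f$ satisfies \eqref{small}, as well as \eqref{short} with $\kappa=2/5$. But if $g\in\CN(\beta)$, then $|L(\sigma,f*g)|\asymp(\sigma-1)^z$ as $\sigma\to1^+$, which is impossible for a holomorphic function.
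\end{remark}

\begin{remark}
By \cite{Ra} again, the M\"obius function satisfies \eqref{short} with $\kappa=2/5$ and any $A$. So Theorem \ref{selberg} yields an entire element $L(s,g)/\zeta(s)$ of the Selberg class whose coefficients at primes tend to $-1$, and which vanishes at $s=1$. Hence not even a functional equation rules out the exceptional case of \cite{K13}. In particular, the prime number theorem, studied for this class in \cite{KP}, does not follow from Selberg's axioms.
\end{remark}

\subsection{Notation}
We write $\tau_k$ for the $k$-fold divisor function and $f^{-1}$ for the Dirichlet inverse of $f$, so that $|f|,|f^{-1}|\le\tau_D$ when $f\in\CF(D)$. The largest prime factor of $n$ is $P^+(n)$, and $\Omega(n)$ counts its prime factors with multiplicity. The unit mass at $x$ is $\delta_x$, and $F^*(s)=\overline{F(1-\bar s)}$. The letters $c$ and $C$ stand for positive constants that may change from line to line. Since $\log p>2$ for $p>7$, we have that
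\eq{g(n)}{
|g(n)|\le(\log n)^{-\beta}\quad(n>1,\ g\in\CN(\beta)).
}

\subsection{Overview of the proof}
There are two steps. In the first one, we multiply $L(s,f)$ by a factor $1+\int_1^\infty r(x)x^{-s}dx$, with $r$ small, so as to make it entire. The hypothesis allows us to write $L(s,f)$ as a limit of entire functions $G_j$, where $G_{j+1}-G_j$ is small in a strip of width about $4^{-j}$ around the line $\sigma=1$. We would like to discard the ratios $G_{j+1}/G_j$. The difficulty is that $G_j$ may have zeroes in this strip, and their location is unknown. So we choose a contour that avoids them, and we factor $G_{j+1}/G_j$ along it into two pieces, one holomorphic and non-vanishing on each side. Only the piece belonging to the right side is discarded. The threshold $D+1$ appears because $|G_{j+1}-G_j|\ll4^{j(1-A)}$, roughly, whereas $|G_j|\gg4^{-jD}$ on the contour.

In the second step, we replace the continuous factor by an Euler product. Any measure can be moved onto the primes in such a way that the error has many vanishing moments on short intervals, and the Mellin transform of that error continues analytically. Composite numbers contribute only to second order, so the contraction principle applies.

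Several ingredients are borrowed. The factorization along a contour is that of Wiener and Hopf, and iterating it gives a discrete form of the similarity principle of Bers and Vekua. The use of an approximate inverse of $L(s,f)$ is familiar from zero density estimates. Discretizing a continuous model is standard for Beurling primes \cite{DMV}. Seip \cite{Sei}, Bochkov and Romanov \cite{BR} and Andersson \cite{An} used primes in short intervals to construct Euler products with prescribed zeroes. In those works the zeroes are chosen and the multiplicative function is built to fit them, whereas here $f$ is given.

\subsection{Outline of the paper}
In Section \ref{additional} we formulate the two steps as Theorems \ref{factor} and \ref{discrete}. The functions $G_j$ are constructed in Section \ref{approx}. Theorems \ref{factor} and \ref{discrete} are proven in Sections \ref{factor-proof} and \ref{discrete-proof}, and they are combined in Section \ref{main-proof}. The corollaries are deduced in Section \ref{cor-proof}.

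\section{Additional results}\label{additional}

Fix $\beta>0$ and set
\[
w(x)=\min\{x,1\}(1+|\log x|)^{-1-\beta}\quad(x>0).
\]
Let $x_0>7$ be a large absolute constant. Put $x_{j+1}=x_j+x_j^{3/5}$ for $j\ge0$ and $x_j=2^jx_0$ for $j<0$, and let $I_j=[x_j,x_{j+1})$. For a measurable function $r$ and a locally finite complex measure $\nu$ on $(0,\infty)$, we define
\[
[r]=\sup_{x>0}\frac{|r(x)|}{w(x)}\qquad\text{and}\qquad\|\nu\|=\sup_j\frac{|\nu|(I_j)}{\int_{I_j}w(x)dx}.
\]
Let $\CM$ be the Banach space of measures with $\|\nu\|<\infty$. We identify $r$ with the measure $r(x)dx$, so that $\|r\|\le[r]$. If $\nu\in\CM$, then $\hat\nu(s)=\int x^{-s}d\nu(x)$ converges absolutely for $1\le\sigma\le2$. The convolution $(r*\nu)(x)=\int r(x/y)y^{-1}d\nu(y)$ has transform $\hat r\hat\nu$. Since $w*w\ll w$ and $w$ varies by a bounded factor on dyadic intervals, we have that
\eq{algebra}{
[r*\nu]\ll[r]\cdot\|\nu\|.
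}

We refer to the hypotheses of Theorems \ref{entire} and \ref{selberg} as Case I and Case II, respectively. We set $\omega(\tau)=\tau^{1/\theta}$ in Case I and $\omega(\tau)=\log\tau$ in Case II.

\begin{theorem}\label{factor}
In either case, and for each $\epsilon>0$, there is a function $r$ supported on $[1,\infty)$, with $[r]\le\epsilon$, such that $L(s,f)(1+\hat r(s))$ extends to an entire function whose modulus is at most $e^{O(\omega(\tau))}$ in every vertical strip.
\end{theorem}

\begin{theorem}\label{discrete}
There are a bounded linear operator $H:\CM\to\CM$ and a number $\eta>0$, depending only on $\beta$, with the following properties.
\begin{enumerate}
\item[(a)] For each $\nu\in\CM$, the function $\widehat{H\nu}$ continues holomorphically to the half-plane $\sigma<2$. For each $\sigma_0$, there is some $C=C(\sigma_0)$ such that $\widehat{H\nu}(s)\ll_{\beta,\sigma_0}\|\nu\|\tau^C$ when $\sigma_0\le\sigma\le2$.
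\item[(b)] If $K:\CM\to\CM$ is an $\SR$-linear operator of norm at most $\eta$, then there are $g\in\CN(\beta)$ and $\nu\in\CM$ such that $L(s,g)=\widehat{H\nu}(s)+\widehat{K\nu}(s)$ for $1\le\sigma\le2$.
\end{enumerate}
\end{theorem}

We shall use four classical results. Huxley's theorem \cite{Hu} states that $[x,x+y)$ contains $(1+o(1))y/\log x$ primes when $x^{7/12+\epsilon}\le y\le x$. Shiu's theorem \cite{Sh} implies that, for multiplicative $b$ with $|b|\le\tau_k$,
\eq{shiu}{
\sum_{x\le n\le x+y}|b(n)|\ll_k\frac y{\log x}\exp\Big\{\sum_{p\le x}\frac{|b(p)|}p\Big\}\quad(x\ge2,\ x^{1/3}\le y\le x).
}
Gallagher's lemma \cite[Theorem 1]{Ga} states that, if $\sum|c_n|<\infty$ and $U\ge1$, then
\eq{gallagher}{
\int_{-U}^U\Big|\sum_nc_nn^{-it}\Big|^2dt\ll U^2\int_0^\infty\Big|\sum_{x<n\le xe^{1/U}}c_n\Big|^2\frac{dx}x.
}
Lastly, let $F$ be entire, with $|F|\le e^{O(\omega(\tau))}$ for $\sigma\ge0$ and $|F|\asymp1$ for $\sigma\ge2$, and fix $0<\sigma_1<\sigma_2$. By the lemmas of Jensen and Landau \cite[Lemmas 6.1 and 6.3]{MV}, $F$ has $O(\omega(\tau))$ zeroes $\rho$ with $\Re(\rho)\ge\sigma_1$ and $|\Im(\rho)-t|\le1$. Summing over these zeroes, we have that
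\eq{landau}{
\frac{F'}F(s)=\sum_\rho\frac1{s-\rho}+O(\omega(\tau))\quad(\sigma_2\le\sigma\le4).
}

\section{Entire approximations to $L(s,f)$}\label{approx}

Let $\ell_0$ be a large parameter and $\ell_j=4^j\ell_0$. We set
\[
(T_j,A')=\begin{cases}(\ell_j^\theta,\ A-\theta)&\text{in Case I},\\(e^{\kappa\ell_j},\ A)&\text{in Case II},\end{cases}
\]
so that $A'>D+1+\beta$. In both cases, the hypothesis implies that
\eq{hyp}{
\sum_{x<n\le x+y}f(n)\ll\frac{x}{T_j\ell_j^{A'}}\quad(x\ge e^{\ell_j},\ 0\le y\le2x/T_j).
}
Fix $m\in\SN$, independent of $\ell_0$, such that $T_{j+m}\ge12T_j$ for all $j$. In this section and the next one, constants may depend on $f,D,A,\beta,\theta$ and $\kappa$. They are independent of $j$ and, except in bounds of the form $e^{O(\omega(\tau))}$, of $\ell_0$.

Fix a smooth function $\psi:\SR\to[0,1]$ that is supported on $[-1,2]$ and equals $1$ on $[0,1]$. Define
\[
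P_j(s)=\sum_n\frac{f(n)}{n^s}\psi\Big(\frac{\log n}{\ell_j}\Big)\qquad\text{and}\qquad N_j(s)=\sum_n\frac{f^{-1}(n)}{n^s}\psi\Big(\frac{\log n}{\ell_j}\Big).
\]
Next, let $\phi(u)=\frac1{2\pi}\int_\SR\psi(|\xi|)e^{i\xi u}d\xi$, which is a Schwartz function, and put
\[
\phi_j(u)=T_j\phi(T_ju)e^{-u^2/\ell_j}.
\]
Evaluating a Gaussian integral, we find that
\[
\Phi_j(s):=\int_\SR\phi_j(u)e^{-(s-1)u}du=\sqrt{\frac{\ell_j}{4\pi}}\int_\SR\psi\Big(\frac{|\xi|}{T_j}\Big)e^{\ell_j(s-1-i\xi)^2/4}d\xi.
\]
The last expression equals $1$ if $\psi$ is replaced by $1$. Consequently,
\eq{filter}{
|1-\Phi_j(s)|&\le e^{\ell_j(\sigma-1)^2/4}\qquad\qquad\quad(t\in\SR),\\
|1-\Phi_j(s)|&\le e^{\ell_j(\sigma-1)^2/4-\ell_jT_j^2/16}\quad(|t|\le T_j/2),\\
|\Phi_j(s)|&\le e^{\ell_j(\sigma-1)^2/4-\ell_jt^2/16}\ \quad(|t|\ge4T_j).
}
Finally, we set
\[
R_j=(P_{j+1}-P_j)\Phi_j\qquad\text{and}\qquad G_j=P_j+\sum_{k\ge j}(P_{k+1}-P_k)(1-\Phi_k).
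\]

\begin{lemma}\label{G-basic}
The functions $G_j$ are entire, $G_{j+1}=G_j+R_j$, and $G_j(s)\to L(s,f)$ as $j\to\infty$ when $\sigma>1$. In every vertical strip, $|G_0(s)|\le e^{O(\omega(\tau))}$.
\end{lemma}

\begin{proof}
In a fixed strip, \eqref{filter} shows that the $k$-th summand defining $G_j$ has modulus at most $e^{C\ell_k}$, and at most $e^{C\ell_k-\ell_kT_k^2/16}$ if $T_k\ge2|t|$. Moreover, $\ell_k\ll\omega(\tau)$ whenever $T_k<2|t|$. All claims follow.
\end{proof}

The next lemma is the only place where the hypothesis \eqref{hyp} is used.

\begin{lemma}\label{R-bounds}
We have $R_j=\hat q_j$, where $q_j(x)\ll\ell_j^{-A'}e^{-d^2/\ell_j}$ and $d$ is the distance of $\log x$ from $[\ell_j,8\ell_j]$. Moreover, for each fixed $C\ge1$,
\begin{align}
R_j(s)&\ll_C\ell_j^{1-A'}&&(1-C/\ell_j\le\sigma\le2),\label{R-sup}\\
\int_\SR|R_j(\sigma+it)|^2dt&\ll_C\ell_j^{1-2A'}&&(|\sigma-1|\le C/\ell_j),\label{R-mean}\\
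|R_j(s)|&\le e^{-t^2}&&(|\sigma-1|\le2/\ell_j,\ |t|\ge4T_j).\label{R-high}
\end{align}
\end{lemma}

\begin{proof}
The identity $R_j=\hat q_j$ holds for all $s$ with
\[
q_j(x)=\sum_{\ell_j<\log n\le8\ell_j}\frac{f(n)}n\Big\{\psi\Big(\frac{\log n}{4\ell_j}\Big)-\psi\Big(\frac{\log n}{\ell_j}\Big)\Big\}\phi_j\Big(\log\frac xn\Big).
\]
Split the range of $\log n$ into intervals $(u,u+1/T_j]$. On each of them, the supremum and the total variation of the coefficient of $f(n)$ are
\[
\ll e^{-u}T_j(1+T_j|\log x-u|)^{-2}e^{-d^2/\ell_j}.
\]
Partial summation and \eqref{hyp}, followed by summation over $u$, give the bound for $q_j$. Integrating this bound yields \eqref{R-sup}, and Plancherel's identity yields \eqref{R-mean}. Finally, \eqref{R-high} follows from \eqref{filter}, because $P_{j+1}-P_j\ll\ell_j^D$ in the stated region and $\ell_0$ is large.
\end{proof}

\begin{lemma}\label{G-bounds}
Let $|\sigma-1|\le6/\ell_j$.
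\begin{enumerate}
\item[(a)] For all $t$, we have $|G_j(1+1/\ell_j+it)|\gg\ell_j^{-D}$. If $|t|\le6T_j$ and $|t-t'|\le6/\ell_j$, then
\[
G_j(\sigma+it)\ll|G_j(1+1/\ell_j+it')|.
\]
\item[(b)] We have that
\[
\int_{-6T_j}^{6T_j}|1-(G_jN_{j+m})(\sigma+it)|^2dt\ll\frac1{\ell_j}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) On the line $\Re(s)=1+1/\ell_j$, the Euler product gives $|L(s,f)|\gg\ell_j^{-D}$, whereas $L(s,f)-G_j(s)=\sum_{k\ge j}R_k(s)\ll\ell_j^{1-A'}$ by \eqref{R-sup}. Since $A'>D+1$ and $\ell_0$ is large, we find that $|G_j(s)|\asymp|L(s,f)|\gg\ell_j^{-D}$ on this line.

Set $\ell=\ell_{j+m}\asymp\ell_j$. For $|t|\le6T_j\le T_{j+m}/2$, relation \eqref{filter} implies that
\eq{G-P}{
G_j(s)=P_{j+m}(s)-\sum_{j\le k<j+m}R_k(s)+O(e^{-\ell_jT_j}).
}
Write $\psi(u)e^{(1+(1-\sigma)\ell)u}=\int_\SR\Psi(\xi)e^{-i\xi u}d\xi$. Then $\Psi(\xi)\ll_C(1+|\xi|)^{-C}$ for every $C$, uniformly in $\sigma$, and
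\eq{fourier}{
P_{j+m}(s)=\int_\SR\Psi(\xi)L\Big(1+\frac{1+i\xi}\ell+it,f\Big)d\xi.
}
Mertens' estimates show that
\eq{mertens}{
\sum_{p\le x}\frac{|p^{ih}-1|}p\le2\log(2+|h|\log x)+O(1)\quad(x\ge2,\ h\in\SR).
}
In addition, $\log|L(1+1/\log x+it,f)|=\sum_{p\le x}\Re(f(p)p^{-it})/p+O(1)$. Hence the value of the $L$-function in \eqref{fourier} is $\ll(2+|\xi|)^{2D}|L(1+1/\ell_j+it',f)|$. Inserting this bound into \eqref{fourier}, and using \eqref{G-P} and \eqref{R-sup}, proves part (a).

\medskip

(b) We have $N_{j+m}(s)\ll\ell^D$. So, by \eqref{G-P} and \eqref{R-mean}, it suffices to prove the claim with $P_{j+m}$ in place of $G_j$. The Dirichlet polynomial $P_{j+m}N_{j+m}-1$ consists of the terms of $P_{j+m}N_{j+m}$ with $n>e^\ell$. Thus \eqref{fourier} and its analogue for $N_{j+m}$ give
\[
(P_{j+m}N_{j+m})(s)-1=\iint\Psi(\xi)\Psi(\xi')\sum_{n>e^\ell}\frac{b_{\xi,\xi'}(n)}{n^{1+1/\ell+it}}\,d\xi\,d\xi',
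\]
where $b_{\xi,\xi'}$ is the convolution of $f(n)n^{-i\xi/\ell}$ with $f^{-1}(n)n^{-i\xi'/\ell}$. This function is multiplicative and bounded by $\tau_{2D}$, and $|b_{\xi,\xi'}(p)|\le D|p^{i(\xi-\xi')/\ell}-1|$. Let $U=6T_j$, so that $U\le\sqrt x$ for $x\ge e^{\ell-1}$. Relations \eqref{gallagher}, \eqref{shiu} and \eqref{mertens} imply that
\[
\int_{-U}^U\Big|\sum_{n>e^\ell}\frac{b_{\xi,\xi'}(n)}{n^{1+1/\ell+it}}\Big|^2dt\ll\int_{\ell-1}^\infty\Big(2+\frac{|\xi-\xi'|u}\ell\Big)^{4D}\frac{e^{-2u/\ell}}{u^2}du\ll\frac{(2+|\xi-\xi'|)^{4D}}\ell.
\]
Minkowski's inequality completes the proof.
\end{proof}

\section{Proof of Theorem \ref{factor}}\label{factor-proof}

\subsection{Choice of the contours}
Consider the points $s_{j,n}=1+(1+in)/\ell_j$, where $n$ is an integer with $|n|\le5T_j\ell_j$. By Lemma \ref{G-bounds}(a), the functions $z\mapsto G_j(s_{j,n}+z/\ell_j)/G_j(s_{j,n})$ are uniformly bounded for $|z|<4$, and they equal $1$ at the origin. Any function with these two properties is $\gg1$ in modulus on some circle $|z|=\varrho$ with $2\le\varrho\le3$. (Otherwise, Montel's theorem would produce a non-zero holomorphic function with a zero on each of these circles.) So there is an open disc with centre $s_{j,n}$ and radius in $[2/\ell_j,3/\ell_j]$, on whose boundary $|G_j|\gg\ell_j^{-D}$.

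Let $\CW_j$ be the union of these discs over $n$. Since $1.9^2+0.5^2<4$, we have that
\eq{boxes}{
\{1-0.9/\ell_j\le\sigma\le1,\ |t|\le4T_j\}\subset\CW_j\subset\{\sigma\ge1-2/\ell_j,\ |t|\le6T_j\}.
}
Define the decreasing sequence of open sets
\[
\CU_j=\{\sigma>1\}\cup\bigcup_{k\ge j}\CW_k,
\]
each of which contains the half-plane $\sigma\ge1$. Let $\CC_j$ be the boundary of $\CU_j$, oriented so that $\CU_j$ lies on its right. By \eqref{boxes}, every point of $\overline{\CW_k}$ with $\sigma\le1$ and $|t|\le4T_{k-1}$ lies in $\CW_{k-1}$. Thus $\CC_j$ is a locally finite union of circular arcs. Let $\CC_{j,k}$ be the part of $\CC_j$ that comes from $\CW_k$. It has length $O(T_k)$, and it is disjoint from $\CW_{k+m}$. So, for $s\in\CC_{j,k}$, we have that
\eq{location}{
1-2/\ell_k\le\sigma\le1-c/\ell_k,\qquad\text{and}\qquad|t|>4T_{k-1}\ \text{ if }k>j.
}

On $\CC_{j,j}$, we have $|G_j|\gg\ell_j^{-D}$, and therefore $R_j/G_j\ll\ell_j^{D+1-A'}$. Now let $k>j$. By \eqref{R-high} and \eqref{location}, each of $R_j,\dots,R_{k-1}$ is bounded on $\CC_{j,k}$ by $e^{-T_{k-1}^2}\ll_C(T_k\ell_k)^{-C}$, for any $C$. As $G_j=G_k-R_j-\dots-R_{k-1}$, we deduce that $|G_j|\gg\ell_k^{-D}$ there. Consequently, if $\ell_0$ is large, then $|R_j/G_j|\le1/2$ on the whole of $\CC_j$, and
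\[
\lambda_j:=\log(1+R_j/G_j)
\]
is holomorphic in a neighbourhood of $\CC_j$, where it satisfies $G_{j+1}=G_je^{\lambda_j}$. We also obtain that
\eq{far}{
\int_{\CC_{j,k}}\big(|\lambda_j|+|R_jN_{j+m}|\big)|ds|\ll_C\ell_k^{-C}\quad(k>j).
}

To treat $\CC_{j,j}$, we apply the mean value inequality inside the discs $|s-s_{j,n}|\le4/\ell_j$, which have bounded overlap. For any entire function $F$, this gives
\[
\int_{\CC_{j,j}}|F|^2|ds|\ll\max_{|\sigma-1|\le6/\ell_j}\int_{-6T_j}^{6T_j}|F(\sigma+it)|^2dt.
\]
So \eqref{R-mean} implies that
\eq{near-1}{
\int_{\CC_{j,j}}|\lambda_j|^2|ds|\ll\int_{\CC_{j,j}}|R_j/G_j|^2|ds|\ll\ell_j^{2D+1-2A'}\le\ell_j^{D-A'}\le\frac1{\ell_j}.
}
Furthermore,
\[
\lambda_j-R_jN_{j+m}=\frac{R_j}{G_j}(1-G_jN_{j+m})+O(|R_j/G_j|^2).
\]
The Cauchy--Schwarz inequality, \eqref{near-1} and Lemma \ref{G-bounds}(b) then yield the estimate
\eq{near-2}{
\int_{\CC_{j,j}}|\lambda_j-R_jN_{j+m}|\,|ds|\ll\ell_j^{D-A'}.
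}

\subsection{The Cauchy integrals}
For $s\notin\CC_j$, set
\[
V_j(s)=\frac1{2\pi i}\int_{\CC_j}\frac{\lambda_j(z)}{s-z}dz.
\]
If $\sigma>1$, then $V_j(s)=\hat v_j(s)$, where $v_j(x)=0$ for $x<1$ and
\[
v_j(x)=\frac1{2\pi i}\int_{\CC_j}\lambda_j(z)x^{z-1}dz\quad(x\ge1).
\]
We compare $\lambda_j$ with $R_jN_{j+m}$, which is entire and, by \eqref{R-high}, decays rapidly between $\CC_j$ and the line $\Re(z)=1$. Shifting the contour to this line and applying Mellin inversion and Lemma \ref{R-bounds}, we find that
\[
\frac1{2\pi i}\int_{\CC_j}(R_jN_{j+m})(z)x^{z-1}dz=\sum_n\frac{f^{-1}(n)}n\psi\Big(\frac{\log n}{\ell_{j+m}}\Big)q_j\Big(\frac xn\Big)\ll\ell_j^{D-A'}x^{-1/\ell_j}.
\]
The difference between this integral and $v_j(x)$ is controlled by \eqref{location}, \eqref{far} and \eqref{near-2}. Summing over $j$, we conclude that
\[
\sum_{j\ge0}|v_j(x)|\ll\sum_{k\ge0}\ell_k^{D-A'}x^{-c/\ell_k}\ll(\ell_0+\log x)^{D-A'}\quad(x\ge1).
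\]
Thus $v=\sum_jv_j$ satisfies $[v]\ll\ell_0^{D+1+\beta-A'}$, which tends to $0$ as $\ell_0\to\infty$. Let $r=\sum_{k\ge1}(-v)^{*k}/k!$. This function is supported on $[1,\infty)$, and \eqref{algebra} implies that $[r]\le\epsilon$ if $\ell_0$ is large enough. Moreover,
\eq{r}{
1+\hat r(s)=\exp\Big\{-\sum_{j\ge0}V_j(s)\Big\}\quad(\sigma>1).
}

\subsection{Completion of the proof}
For $J\in\SN$, and away from the contours, define
\[
M_J=\Big(G_0+\sum_{j<J}R_j{\bf 1}_{\CU_j}\Big)\exp\Big\{-\sum_{j<J}V_j\Big\}.
\]
We claim that $M_J$ extends to an entire function. First, $V_j-\lambda_j{\bf 1}_{\CU_j}$ extends holomorphically across each point of $\CC_j$. This follows from Cauchy's formula for $\lambda_j$ on the intersection of $\CU_j$ with a small disc around that point. Now fix a point $s_0$. Since the sets $\CU_j$ decrease, there are $0\le j_1\le j_2\le J$ such that $s_0\in\CU_j$ for $j<j_1$, $s_0\in\CC_j$ for $j_1\le j<j_2$, and $s_0\notin\overline{\CU_j}$ for $j_2\le j<J$. Near $s_0$, we then have that
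\[
G_0+\sum_{j<J}R_j{\bf 1}_{\CU_j}=G_{j_1}\exp\Big\{\sum_{j_1\le j<j_2}\lambda_j{\bf 1}_{\CU_j}\Big\}.
\]
So all the discontinuities cancel, and the claim follows.

Next, let $\Re(s_0)\le3/2$. As $\log|M_J|$ is subharmonic, its value at $s_0$ is at most its mean over the disc $|s-s_0|\le1/2$. On this disc, $\sum_j|R_j|{\bf 1}_{\CU_j}\ll1$ by \eqref{R-sup}. The mean of $|V_j|$ over the disc is
\[
\ll\int_{\CC_j}\frac{|\lambda_j(z)|\,|dz|}{1+|z-s_0|}\ll\ell_j^{-1/2}.
\]
Here we used \eqref{far}, \eqref{near-1} and the Cauchy--Schwarz inequality, noting that $\CC_{j,j}$ has length $O(1)$ in each horizontal strip of height $1$. Therefore
\[
M_J(s_0)\ll1+\max_{|s-s_0|\le1/2}|G_0(s)|,
\]
uniformly in $J$. For $\sigma>1$, we have $M_J=G_J\exp\{-\sum_{j<J}V_j\}$, which tends to $L(s,f)(1+\hat r(s))$ by Lemma \ref{G-basic} and \eqref{r}. By Vitali's theorem, $M_J$ converges to a holomorphic function throughout $\sigma<3/2$. The required growth follows from that of $G_0$, which completes the proof of Theorem \ref{factor}.\qed

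\section{Proof of Theorem \ref{discrete}}\label{discrete-proof}

For a sequence $u=(u_p)_{p\ge x_0}$, let $|u|_\beta=\sup_p|u_p|(\log p)^\beta$. We identify $u$ with the measure $\sum u_p\delta_p$. If $x_0$ is large, then Huxley's theorem shows that $I_j$ contains $\asymp x_j^{3/5}/\log x_j$ primes for each $j\ge0$. In particular, $\|u\|\ll|u|_\beta$.

\begin{proof}[Proof of part (a)]
Given $\nu\in\CM$, let $\nu'$ be obtained by distributing the mass $\nu(I_j)$ equally among the primes of $I_j$, for each $j\ge0$. Then $|\nu'|_\beta\ll\|\nu\|$.

Group the intervals $I_j$, $j\ge0$, into consecutive blocks $B_i=[y_i,y_{i+1})$ of length $\asymp y_i^{2/3}$. Let $\pi_i$ be the number of primes in $B_i$, and put $\xi_i(x)=(x-y_i)/(y_{i+1}-y_i)$. Since $\nu-\nu'$ has total mass zero on each $I_j\subset B_i$, we have that
\[
\int_{B_i}\xi_i^n\,d(\nu-\nu')\ll_ny_i^{-1/15}|\nu|(B_i)\quad(n\ge0).
\]
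Fix $k$ for the moment. By Huxley's theorem, the matrix with entries $\pi_i^{-1}\sum_{p\in B_i}\xi_i(p)^{n+n'}$, $0\le n,n'<k$, tends to the Hilbert matrix as $i\to\infty$, and the latter is invertible. So, for large $i$, there is a unique polynomial $P$ of degree $<k$ such that the measure $\nu''=\sum_{p\in B_i}P(\xi_i(p))\delta_p$ has the same first $k$ moments on $B_i$ as $\nu-\nu'$. It depends linearly on $\nu$. If $i$ is large enough in terms of $k$ alone, then the factor $y_i^{-1/15}$ ensures that
\[
|\nu''(\{p\})|\le|\nu|(B_i)/\pi_i\quad(p\in B_i).
\]
We may therefore perform this construction on every block with $k=k_i\ge0$, where $k_i\to\infty$ sufficiently slowly. Set
\[
\Pi\nu=\nu'+\nu''\qquad\text{and}\qquad H\nu=\nu-\Pi\nu.
\]
Then $|\Pi\nu|_\beta\ll\|\nu\|$, so $H$ is bounded. Note also that $\Pi\delta_1=0$.

Given $\sigma_0$, fix $k\in\SN$ with $k\ge3(1-\sigma_0)$, and let $\sigma_0\le\sigma\le2$. If $k_i\ge k$, then $H\nu$ annihilates all polynomials of degree $<k$ on $B_i$. So Taylor's theorem gives
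\[
\int_{B_i}x^{-s}d(H\nu)\ll\tau^ky_i^{-\sigma-k/3}|H\nu|(B_i)\ll\tau^k\|\nu\|\int_{B_i}w(x)\frac{dx}x.
\]
This is summable over $i$. The rest of $(0,\infty)$ is a bounded set, over which the integral converges absolutely and is $O(\|\nu\|)$. Part (a) follows.
\end{proof}

For $|u|_\beta\le1$, let $g_u\in\CN(\beta)$ be given by $g_u(p)=u_p$ for $p\ge x_0$ and $g_u(p)=0$ for $p<x_0$. Set
\[
E(u)=\sum_{\Omega(n)\ge2}g_u(n)\delta_n.
\]

\begin{lemma}\label{composite}
If $|u|_\beta,|u'|_\beta\le\delta\le1/2$, then $\|E(u)-E(u')\|\ll\delta|u-u'|_\beta$.
\end{lemma}

\begin{proof}
Let $g\in\CN(\beta)$ have $g(p)=(\log p)^{-\beta}$ for all $p>7$. If $\Omega(n)\ge2$, then
\[
|g_u(n)-g_{u'}(n)|\le\Omega(n)\delta^{\Omega(n)-1}|u-u'|_\beta\,g(n)\le2\delta|u-u'|_\beta\,g(n).
\]
So it suffices to show that $\sum_{n\in I_j}g(n)\ll x^{3/5}(\log x)^{-1-\beta}$ for $j\ge0$, where $x=x_j$.

Let $k=\lceil1+1/\beta\rceil$ and $z=x^{1/(2k)}$. If $n\in I_j$ and $P^+(n)\le z$, then $n$ is a product of $k$ integers, each at least $z$. In this case $g(n)\ll(\log x)^{-k\beta}\le(\log x)^{-1-\beta}$, by \eqref{g(n)}. If $P^+(n)>z$, then $g(n)\ll(\log x)^{-\beta}b(n)$, where $b$ is completely multiplicative with $b(p)=g(p)$ for $p\le z$ and $b(p)=1$ for $p>z$. Since $\sum_{p\le x}b(p)/p\ll1$, relation \eqref{shiu} yields $\sum_{n\in I_j}b(n)\ll x^{3/5}/\log x$, as needed.
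\end{proof}

\begin{proof}[Proof of part (b)]
Let $\eta\le1/2$, so that $1+K$ is invertible, and consider the map
\[
u\mapsto-\Pi(1+K)^{-1}(\delta_1+E(u))
\]
on the ball $|u|_\beta\le\delta$. Since $\Pi\delta_1=0$ and $E(0)=0$, Lemma \ref{composite} shows that its values have norm $O(\eta+\delta^2)$ and that its Lipschitz constant is $O(\delta)$. If first $\delta$ and then $\eta$ are chosen small enough, it is a contraction of the ball into itself. Let $u$ be its fixed point and $\nu=(1+K)^{-1}(\delta_1+E(u))$. Then $u=-\Pi\nu$, and thus
\[
\sum_ng_u(n)\delta_n=\delta_1+E(u)+u=\nu+K\nu-\Pi\nu=H\nu+K\nu.\qedhere
\]
\end{proof}

\section{Proof of Theorems \ref{entire} and \ref{selberg}}\label{main-proof}

\begin{proof}[Proof of Theorem \ref{entire}]
Take $r$ as in Theorem \ref{factor} and let $K\nu=r*H\nu$. By \eqref{algebra}, this operator has norm at most $\eta$ if $\epsilon$ is small. Theorem \ref{discrete}(b) then supplies $g\in\CN(\beta)$ and $\nu\in\CM$ such that
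\[
L(s,f*g)=L(s,f)(1+\hat r(s))\cdot\widehat{H\nu}(s)\quad(1<\sigma<2).
\]
By Theorems \ref{factor} and \ref{discrete}(a), the right hand side continues to $\sigma<2$ and satisfies \eqref{growth}.
\end{proof}

For Theorem \ref{selberg} we need to introduce a symmetry. Given $k\in\SN$ and $Q\ge1$, let
\[
X_{k,Q}(s)=Q^{1-2s}\Big(\frac{\Gamma(4-s)}{\Gamma(s+3)}\Big)^k.
\]
This function is holomorphic for $-3<\sigma<4$, and $X_{k,Q}X_{k,Q}^*=1$. Hence every function of the form $F=Z+X_{k,Q}Z^*$ satisfies $F=X_{k,Q}F^*$. By Stirling's formula,
\eq{stirling}{
X_{k,Q}(s)\ll_kQ^{-1/2}\tau^{-k/2}\quad(3/4\le\sigma\le3).
}
Moreover, Mellin inversion on the lines $\sigma=3/4$ and $\sigma=3$ shows that, for $R$ holomorphic on this strip,
\eq{inversion}{
|R(s)|\le\epsilon\tau^{-2}\quad(3/4\le\sigma\le3)\qquad\implies\qquad R=\hat r\ \text{ with }\ [r]\ll\epsilon.
}

\begin{lemma}\label{symmetric}
Let $M$ be an entire function of polynomial growth in vertical strips, with $M\neq0$ for $\sigma>1$ and $|M|\asymp1$ for $\sigma\ge2$. For each $\epsilon>0$, there are $k$, $Q$ and $r_1$, with $[r_1]\le\epsilon$, such that $F_0=M(1+\hat r_1)$ continues holomorphically to $-2<\sigma<3$, has polynomial growth there, and satisfies $F_0=X_{k,Q}F_0^*$.
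\end{lemma}

\begin{proof}
Let $\rho$ run over the zeroes of $M$ with $\Re(\rho)\ge1/2$, of which there are $O(\log\tau)$ with $|\Im(\rho)-t|\le1$. For $-4\le\sigma\le5$, put
\[
W(s)=\prod_\rho\Big(-\tan\frac{s-\rho}{10}\cdot\tan\frac{s-1+\bar\rho}{10}\Big).
\]
Each factor has modulus at most $1$, and it equals $1+O(e^{-|t-\Im(\rho)|/5})$. So $W$ is holomorphic, $|W|\le1$ and $W^*=W$. For $2/3\le\sigma\le4$, the function $W'/W$ satisfies \eqref{landau} with the same sum as $M'/M$. Thus $Y=M/W$ is holomorphic and non-vanishing in this strip, with $Y'/Y\ll\log\tau$. As $\log|Y(3+it)|\ll\log\tau$, we find that $Y^{\pm1}\ll\tau^C$ there, for some $C$.

We approximate $Y$ by a function defined on a wider strip. Let $\Delta$ be large, set $y_z=(\Delta(2+|\Im(z)|))^{24(C+1)}$, and define
\[
Z(s)=\frac1{2\pi i}\int_{\Re(z)=4}Y(z)\frac{e^{(z-s)^2}}{z-s}dz-\frac1{2\pi i}\int_{\Re(z)=2/3}Y(z)\frac{1-y_z^{z-s}}{z-s}e^{(z-s)^2}dz.
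\]
The second integrand is entire in $s$. So $Z$ is holomorphic for $\sigma<4$, and it has polynomial growth for $-2\le\sigma\le3$. If $3/4\le\sigma\le3$, then omitting the term $y_z^{z-s}$ gives $Y(s)$, by Cauchy's formula. Since $|y_z^{z-s}|\le y_z^{-1/12}$, we deduce that
\[
Z(s)-Y(s)\ll\tau^C(\Delta\tau)^{-2C-2}\quad(3/4\le\sigma\le3).
\]
Now set $F_0=W\cdot(Z+X_{k,Q}Z^*)$, which has the required symmetry and growth. Then
\[
\frac{F_0}M-1=\frac{Z-Y+X_{k,Q}Z^*}Y\quad(3/4\le\sigma\le3).
\]
Choosing $\Delta$, $k$ and $Q$ large, in this order, and applying \eqref{stirling} and \eqref{inversion} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{selberg}]
Let $\epsilon$ be small and take $r$ as in Theorem \ref{factor}. Then $|\hat r|\le1/2$ for $\sigma\ge1$, so Lemma \ref{symmetric} applies to $M(s)=L(s,f)(1+\hat r(s))$. We obtain a function
\[
F_0(s)=L(s,f)(1+\hat r_2(s)),\qquad\text{where}\quad r_2=r+r_1+r*r_1,
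\]
such that $[r_2]\ll\epsilon$ and $F_0=X_{k_1,Q_1}F_0^*$ for some $k_1$ and $Q_1$.

Given $\nu\in\CM$, write $h=H\nu$. By Theorem \ref{discrete}(a), \eqref{stirling} and \eqref{inversion}, we can choose $k_2$ and $Q_2$, independently of $\nu$, so that $X_{k_2,Q_2}\hat h^*$ is the transform of a function $h^\sharp$ with $[h^\sharp]\le\epsilon\|\nu\|$. The operator
\[
K\nu=h^\sharp+r_2*h+r_2*h^\sharp
\]
is $\SR$-linear and has norm $O(\epsilon)$. Hence Theorem \ref{discrete}(b) yields $g\in\CN(\beta)$ and $\nu\in\CM$ such that
\[
F(s):=L(s,f*g)=F_0(s)\big(\hat h(s)+X_{k_2,Q_2}(s)\hat h^*(s)\big)\quad(1<\sigma<2).
\]
The right hand side is holomorphic and of polynomial growth for $-1<\sigma<2$. In this strip, $F=X_{k,Q}F^*$ with $k=k_1+k_2$ and $Q=Q_1Q_2$. That is to say, $\Xi(s)=Q^s\Gamma(s+3)^kF(s)$ is holomorphic for $\sigma>-1$ and satisfies $\Xi=\Xi^*$. This relation extends $\Xi$, and thus $F$, to an entire function of finite order. The remaining axioms of the Selberg class hold because $f*g\in\CF(D+1)$.
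\end{proof}

\section{Proof of Corollaries \ref{iff} and \ref{explicit}}\label{cor-proof}

Write $a=f*g$ and $F(s)=L(s,a)$. Both proofs use the smoothed Perron formula
\eq{perron}{
\frac1{2\pi i}\int_{\sigma=2}\Big(\frac xn\Big)^se^{(s/T)^2}\frac{ds}s={\bf 1}_{n\le x}+O\big(e^{-T^2\log^2(x/n)/4}\big).
}
We may assume throughout that $x$ is large.

\begin{proof}[Proof of Corollary \ref{iff}]
In view of Theorems \ref{entire} and \ref{selberg}, only the converse implications need to be shown. For $2\le T\le\sqrt x$, relations \eqref{perron} and \eqref{shiu}, and a shift of the contour, give
\[
\sum_{n\le x}a(n)\ll\frac{x(\log x)^D}T+\sqrt x\int_\SR|F(1/2+it)|e^{-(t/T)^2}dt.
\]
Note also that $f=a*(\mu g)$ and that $\sum_d|g(d)|/d<\infty$.

(a) Let $\beta\ge1$, $\theta=4\beta$ and $T=(\log x)^\beta$. By \eqref{growth}, the above integral is at most $\exp\{O(T^{2/\theta})\}=\exp\{O(\sqrt{\log x})\}$. So $\sum_{n\le x}a(n)\ll x(\log x)^{D-\beta}$. Using \eqref{g(n)} for $d>\sqrt x$, we find that
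\[
\sum_{n\le x}f(n)\ll\sum_{d\le\sqrt x}|g(d)|\Big|\sum_{n\le x/d}a(n)\Big|+\frac1{(\log x)^\beta}\sum_{n\le x}\tau_{D+2}(n)\ll x(\log x)^{D+1-\beta}.
\]
Since $\beta$ is arbitrary, the claim follows.

(b) By the Phragm\'en--Lindel\"of principle, $F$ has polynomial growth in vertical strips. Taking $T$ to be a small power of $x$, we obtain $\sum_{n\le x}a(n)\ll x^{1-3\kappa}$ for some $\kappa\in(0,1/3)$. We now split the convolution at $d=x^\kappa$. For $0\le y\le x^{1-\kappa}$, relations \eqref{g(n)} and \eqref{shiu} imply that
\[
\sum_{x<n\le x+y}f(n)\ll x^{1-2\kappa}+\frac1{(\log x)^\beta}\sum_{x<n\le x+x^{1-\kappa}}\tau_{D+2}(n)\ll x^{1-\kappa}(\log x)^{D+1-\beta}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{explicit}]
We have $\Lambda_a(p)=(f(p)+g(p))\log p$ and $\sum_{p\le x}|g(p)|\log p\ll x/T$. So \eqref{perron} and the Brun--Titchmarsh inequality yield that
\[
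\sum_{p\le x}f(p)\log p=-\frac1{2\pi i}\int_{\sigma=2}\frac{F'}F(s)x^se^{(s/T)^2}\frac{ds}s+O\Big(\frac xT\Big).
\]
By \eqref{landau} with $\sigma_1=1/8$ and $\sigma_2=1/4$, the function $\tau^{-2-1/\theta}|F'/F|$ is integrable over the strip $1/4\le\sigma\le1/2$. Hence it is integrable over some line $\sigma=\sigma_3\in(1/4,1/2)$ that contains no zeroes of $F$. We move the contour to this line, crossing at heights whose distance from the ordinates of the zeroes in \eqref{landau} is $\gg\tau^{-1/\theta}$. The new integral and the zeroes with $\sigma_3<\Re(\rho)<1/2$ contribute $\ll\sqrt x\,T^{O(1)}\ll x/T$. The remaining residues form the sum in the statement.
\end{proof}

\end{document}
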